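\documentclass[12pt]{amsart}
\usepackage{amssymb,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}
\newcommand{\pr}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\pit}{\frac{\pi}{2}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\bV}{\mathbf{V}}
\newcommand{\ann}{\mathsf{a}_\gamma}
\newcommand{\disc}{\mathsf{d}_\gamma}
\newcommand{\ind}{\operatorname{ind}}
\renewcommand{\div}{\operatorname{div}}

\title{A Willmore theorem for capillary surfaces in the hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove a capillary version of the Marques--Neves theorem. For every contact angle, a rotationally symmetric minimal annulus minimises the capillary Willmore energy among all embedded surfaces in $\mathbb{S}^3_+$, of any genus, whose wet region has Euler characteristic different from $1$. We also characterise equality. In particular, this identifies the capillary minimal surfaces of second least energy in a class containing all radial graphs and all surfaces with an even number of boundary components. For minimal surfaces with contact angle near $\pit$, no topological hypothesis is needed.
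\end{abstract}
\maketitle

\section{Introduction}

In this article, we study regions $\Omega\subset\mathbb{S}^3_+$ for which the capillary energy
\[\cA(\Omega)=|\Sigma|+\cos\gamma\,|S^-|\]
is small. Here $\gamma\in(0,\pit)$ is fixed, $\Sigma$ is the relative boundary of $\Omega$, and $S^-=\bar\Omega\cap\pr\mathbb{S}^3_+$ is the wet region. We call $\Omega$ a \textit{capillary region} if $\Sigma$ is a smooth, compact, properly embedded surface whose outer normal satisfies $\langle\nu,e_0\rangle=-\cos\gamma$ along $\pr\Sigma$, where $e_0$ is the centre of the hemisphere. Such a region is critical for $\cA$ when $\Sigma$ is minimal, and then $\cA/4\pi$ is the density of the corresponding capillary minimal cone in $\mathbb{R}^4_+$.

Among capillary minimal surfaces, the half-equator has the least energy, $\disc:=2\pi(1+\cos\gamma)$. The motivating problem of Zhu \cite{Zhu} is to find the next one:

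\begin{question}[\cite{Zhu}]\label{q}
Which capillary minimal surface in $\mathbb{S}^3_+$ has the second least energy?
\end{question}

For $\gamma=\pit$ one may reflect across the equator, and the solution of the Willmore conjecture by Marques and Neves \cite{MN} shows that the answer is half of the Clifford torus. No such reflection exists at other angles. There, Zhu showed that a capillary minimal surface maximises $\cA$ in its conformal orbit, and obtained an analogue of Urbano's theorem \cite{Ur} when $\cos\gamma<\frac25$, under a sign condition on the boundary curvature. Wang, Xia and Zhang \cite{WXZ} proved Li--Yau type inequalities, which are sharp for discs. The expected answer is a rotationally symmetric annulus. For constructions and uniqueness results concerning such annuli, see \cite{NZ,FT,PZ}.

As in the closed case, it is natural to allow non-minimal surfaces and to consider the conformally invariant \textit{capillary Willmore energy}
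\[\cW(\Omega)=\cA(\Omega)+\frac14\int_\Sigma H^2.\]
By a \textit{standard annulus} we mean an embedded, rotationally symmetric capillary minimal annulus whose wet region consists of two discs. We will see that standard annuli exist, that they are radial graphs, and that their least energy $\ann$ is attained. It satisfies
\[\disc<\ann<4\pi,\qquad \ann\le\pi^2+\tfrac32\pi\cos\gamma.\]
Our main result is the following:

\begin{theorem}\label{thm:main}
Let $\gamma\in(0,\pit)$, and let $\Omega\subset\mathbb{S}^3_+$ be a capillary region such that $\Sigma$ is connected and $\pr\Sigma\ne\emptyset$. If $\chi(S^-)\neq1$, then
\[\cW(\Omega)\ge\ann.\]
Equality holds if and only if $\Sigma$ is the image of a standard annulus of energy $\ann$ under a conformal diffeomorphism of $\mathbb{S}^3_+$.
\end{theorem}

Note that $\chi(S^-)$ has the same parity as the number of components of $\pr\Sigma$. The hypothesis therefore holds, whatever the genus, when that number is even. It also holds when $\pr\Sigma$ is disconnected and either $S^-$ or its complement is connected, and in particular for every radial graph other than a disc. For Question \ref{q}, we obtain:

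\begin{corollary}\label{cor:main}
Let $\Omega$ be a capillary region such that $\Sigma$ is connected, minimal and not totally geodesic. Assume either that $\chi(S^-)\ne1$, or that $\gamma>\gamma_0$, where $\gamma_0<\pit$ is a universal constant. Then $\cA(\Omega)\ge\ann$, with equality only for a standard annulus.
\end{corollary}

We do not settle Question \ref{q} in the remaining case, where $\chi(S^-)=1$ and $\gamma\le\gamma_0$. The mapping degree on which our proof rests is $\pm(\chi(S^-)-1)$, so that case appears to need a different family of competitors.

The overall strategy is that of \cite{MN}. We now describe what replaces its main ingredients.

\subsection{The canonical family}
In $\mathbb{S}^3$, an inequality of Ros \cite{Ros99} bounds the area of parallel surfaces by the Willmore energy. Ordinary parallel surfaces do not preserve the contact angle, so we use those of a Randers metric whose wind is a conformal vector field. Randers metrics were introduced into capillarity by Wang and Xia \cite{WX24}, to prove Heintze--Karcher inequalities in the ball. Our observation is that, in the hemisphere, the resulting parallel regions satisfy the exact analogue of Ros' inequality (Proposition \ref{prop:HK}). Combined with conformal maps, they give a 4-parameter family with energy at most $\cW(\Omega)$.

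\subsection{Min-max and index}
Capillary min-max theories were developed in \cite{LZZ,DD}. We need several parameters and an index bound, and we obtain both from the Allen--Cahn equation, in the spirit of Guaraco \cite{Gu}. The contact angle is usually imposed by a boundary energy, for which convergence of critical points was proven in \cite{KT} under additional assumptions. We instead impose a constant Dirichlet condition (cf.\ \cite{ORS} for minimisers). As the barrier is totally geodesic, Modica's inequality then holds up to the boundary. Below the energy $4\pi$, the limit is smooth by the theory of De Masi, Edelen, Gasparetto and Li \cite{DEGL}.

To identify the limit, we need Zhu's index characterisation without its hypotheses on the angle and boundary curvature (Proposition \ref{prop:urbano}). Our argument uses harmonic vector fields, as in Ros \cite{Ros06}. It compares the second variations of area and energy, as in \cite{EM,FS}, but does so for the Gauss map.

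\subsection{Overview of the paper}
Section \ref{sec:prelim} fixes conventions, and the canonical family is constructed in Section \ref{sec:family}. Surfaces of low index are treated in Section \ref{sec:index}, and rotationally symmetric annuli in Section \ref{sec:rot}. Section \ref{sec:AC} contains the min-max argument. The main results are deduced in Section \ref{sec:proofs}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}
We write $c=\cos\gamma$, $s=\sin\gamma$ and $x=(x_0,x')\in\mathbb{R}\times\mathbb{R}^3$. Let $M=\{x\in\mathbb{S}^3:x_0\ge0\}$, with interior $\mathring M$ and boundary $S$. Subscripts denote components, so $x_a=\langle x,a\rangle$ and $\nu_a=\langle\nu,a\rangle$. The field $V=e_0-x_0x$ is conformal, with $\bar\nabla V=-x_0\operatorname{id}$.

For a capillary region, let $A(X,Y)=\langle\bar\nabla_X\nu,Y\rangle$ have eigenvalues $k_1,k_2$, and set
\[h=\tfrac12H=\tfrac12(k_1+k_2),\qquad k=\tfrac12|k_1-k_2|,\qquad v=1+c\nu_0>0.\]
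Let $\eta,\bar\nu$ be the outer conormals of $\pr\Sigma$ in $\Sigma,S^-$, and let $\kappa$ be the geodesic curvature of $\pr\Sigma$ in $S^-$. Then $\nu=-ce_0+s\bar\nu$ and $\eta=-se_0-c\bar\nu$. Hence $\pr\Sigma$ is a line of curvature, with principal curvature $s\kappa$, and its geodesic curvature in $\Sigma$ is $-c\kappa$. The index form is
\[Q(f)=\int_\Sigma\left(|\nabla f|^2-(|A|^2+2)f^2\right)-\int_{\pr\Sigma}qf^2,\qquad q=-\cot\gamma\,A(\eta,\eta).\]
The functions $v,\nu_1,\nu_2,\nu_3$ satisfy $\pr_\eta f=qf$. If $h$ is constant, then $\Delta\nu=-|A|^2\nu-2hx$. If $h=0$, then $q=c\kappa$.

\subsection{Conformal maps}
Gauss--Bonnet on $\Sigma$ and $S^-$ gives, as in \cite[Section 4]{Zhu},
\begin{equation}\label{eq:GB}
\cW(\Omega)=\int_\Sigma k^2+2\pi\left(\chi(\Sigma)+c\,\chi(S^-)\right),
\end{equation}
so $\cW$ is conformally invariant. For $y=-|y|p\in\mathbb{B}^3$ with $p\in S$, let $\Phi_y$ be the conformal diffeomorphism of $M$ which, in stereographic coordinates centred at $p$, is the dilation by $\frac{1+|y|}{1-|y|}$. With $b=2y/(1+|y|^2)$, its conformal factor is $\sqrt{1-|b|^2}/(1+x_b)$. The curvatures of $\Phi_y(\Sigma)$ are therefore
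\begin{equation}\label{eq:conf}
h_y=\frac{\zeta_b}{\sqrt{1-|b|^2}},\qquad k_y=\frac{(1+x_b)k}{\sqrt{1-|b|^2}},\qquad \zeta_b:=(1+x_b)h-\nu_b.
\end{equation}

\subsection{Sets of finite perimeter}
For $\Omega$ of finite perimeter, $\Sigma$ denotes the reduced boundary in $\mathring M$, and $S^-$ the trace on $S$. The divergence theorem for $V$ gives
\begin{equation}\label{eq:bulk}
\cA(\Omega)=\int_\Sigma v+3c\int_\Omega x_0.
\end{equation}
In particular, $\cA$ is lower semicontinuous in $L^1$. It is the mass of the varifold $\bV(\Omega)=[\Sigma]+c[S^-]$.

We call a 2-varifold in $M$ \textit{stationary} if its first variation vanishes on vector fields tangent to $S$. Adding its reflection then gives a stationary varifold in $\mathbb{S}^3$. So if the mass is less than $4\pi$, the monotonicity formula shows that the density $\Theta(p)=\lim_{r\to0}\|\bV\|(B_r(p))/\pi r^2$ satisfies
\begin{equation}\label{eq:density}
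\Theta<2\ \text{ in }\mathring M,\qquad \Theta<1\ \text{ on }S.
\end{equation}

\section{Parallel regions and the canonical family}\label{sec:family}

In this section, we construct the canonical family, bound its energy and compute its degree.

\subsection{A Randers metric}
Let $F$ be the Finsler metric whose unit vectors are $n+cV$, $|n|=1$. Set
\[\Lambda(x)=\frac{(x_0,sx')}{N},\qquad N^2=s^2+c^2x_0^2,\qquad \omega(x)=\arctan(x_0\cot\gamma).\]
If a tangent vector $w$ has component $w_1$ along $V/|V|$ and orthogonal part $w_2$, then solving $|w/F-cV|=1$ gives
\[F(w)=\sqrt{\frac{w_1^2}{N^4}+\frac{|w_2|^2}{N^2}}-\frac{c|V|w_1}{N^2}=\frac1s\left(|d\Lambda(w)|-d\omega(w)\right).\]
Thus $\Lambda$ maps geodesics of $F$ to great circles, and the distance from $x$ to $\tilde x$ in $M$ is
\begin{equation}\label{eq:D}
D(x,\tilde x)=\tfrac1s\left(d_{\mathbb{S}^3}(\Lambda x,\Lambda\tilde x)+\omega(x)-\omega(\tilde x)\right)<T:=2\pi/s.
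\end{equation}
We define the signed distance and the \textit{parallel regions} of $\Omega$ by
\[\tau_\Omega(x)=D(\bar\Omega,x)-D(x,M\setminus\Omega),\qquad \Omega_t=\{\tau_\Omega<t\}.\]
The level sets of $\tau_\Omega$ are null, as its gradient is nonzero almost everywhere. Geodesics with initial velocity $\nu+cV$ at $\pr\Sigma$ are tangent to $S$, so they remain in $S$. It follows that, for small $|t|$, the $\Omega_t$ form a smooth family of capillary regions, with normal speed $v$.

For $a\in S$ and $r\in(0,\pi)$, formula \eqref{eq:D} gives
\[C(a,r):=\{sD(a,\cdot)<r\}=\{sx_a+c\sin r\,x_0>s\cos r\}.\]
These \textit{caps} are exactly the capillary regions bounded by one umbilic disc, and $C(a,\pit)$ is bounded by a half-equator. We also count $\emptyset$ and $M$ as caps, with $r=0,\pi$. By \eqref{eq:GB}, every cap has $\cA\le\disc$. Each point of $M$ lies on a minimising geodesic from $a$ to $-a$, so $\tau_{C(a,r)}=D(a,\cdot)-r/s$.

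\subsection{Energy of parallel regions}

\begin{proposition}\label{prop:HK}
There is $c_0>0$ such that, for every capillary region $\Omega$ and every $t\in\mathbb{R}$,
\begin{equation}\label{eq:HK}
\cA(\Omega_t)\le\cW(\Omega)-c_0\int_\Sigma\frac{h^2k^2}{1+h^2+k^2}.
\end{equation}
If $th\le0$ on $\Sigma$, then $\cA(\Omega_t)\le\cA(\Omega)$.
\end{proposition}
\begin{proof}
Replacing $(\Omega,c,t)$ by $(M\setminus\bar\Omega,-c,-t)$ changes $\cA$ and $\cW$ by the same constant. It therefore suffices to treat $t>0$, allowing any $c\in(-1,1)$.

Consider a shortest geodesic from $\bar\Omega$ to a point of $\mathring M\setminus\bar\Omega$, with initial velocity $n+cV$. By the first variation formula, $n$ lies in the outer normal cone of $\bar\Omega\subset\mathbb{S}^3$. If the initial point were in $S$, then $n$ would be $-e_0$ or a nonnegative combination of $\nu$ and $-e_0$, so $n_0+c\le0$. This is impossible, since a great circle from $S$ to $\mathring M$ enters transversally. So the geodesic starts in the interior of $\Sigma$, with $n=\nu$.

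For $x\in\Sigma\setminus\pr\Sigma$, let $t_*(x)$ be the time at which this normal geodesic stops minimising or reaches $S$. Before that time, the geodesics are disjoint and have no focal points. Their endpoints form a null set. Let $J$ be the area Jacobian of the front, so the volume element is $vJ\,dA\,dt$. By \eqref{eq:bulk} and the area and coarea formulae, for almost every $t>0$ we have
\begin{equation}\label{eq:rays}
\cA(\Omega_t)=\int_{\{t_*>t\}}(vJ)(t)+3c\int_\Sigma\int_0^{\min(t,t_*)}x_0vJ\ \le\ \int_\Sigma\ \sup_{[0,t_*)}G,
\end{equation}
where $G(t)=(vJ)(t)+3c\int_0^tx_0vJ$. Here we used that $vJ\ge0$.

The velocity $\nu+cV$ is the sum of the unit normal velocity and a conformal field. Adding the evolution equations for these two motions, we find that along each geodesic
\[\dot v=-cx_0v,\qquad\dot J=2(h-cx_0)J,\qquad\dot k_i=-k_i^2-v+cx_0k_i.\]
Consequently
\begin{equation}\label{eq:ode}
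\dot h=-h^2-k^2-v+cx_0h,\qquad\dot k=(cx_0-2h)k,
\end{equation}
and
\[\dot G=2hvJ,\qquad\frac{d}{dt}(h^2J)=-2h(k^2+v)J.\]
Writing $h_\pm=\max(\pm h,0)$, we obtain the monotonicity formula
\begin{equation}\label{eq:mono}
\frac{d}{dt}\left(G+h_+^2J\right)=-2h_+k^2J-2h_-vJ\le0.
\end{equation}

For the rest of the proof, $h,k,v$ without an argument denote initial values. If $h\le0$, then \eqref{eq:mono} gives $G\le v$. If $h>0$, set $t_1=c_1h/(1+h^2+k^2)$. For a small absolute constant $c_1$, the equations above show that $h(t),k(t),J(t)$ stay within a factor $2$ of their initial values on $[0,t_1]$. By \eqref{eq:mono}, the quantity $v+h^2-G(t)$ is then at least $h^2/8$ for $t\le t_1$, and at least $hk^2t_1/8$ for $t\ge t_1$. Inserting these bounds in \eqref{eq:rays} proves both claims for almost every $t$, since \eqref{eq:rays} counts the bulk term of \eqref{eq:bulk} on $\Omega_t\setminus\Omega$ only: throughout \eqref{eq:rays}, the left side is to be read modulo the constant $3c\int_\Omega x_0$, that is,
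\[\cA(\Omega_t)-\cA(\Omega)\le\int_\Sigma\Big(\sup_{[0,t_*)}G-v\Big).\]
Lower semicontinuity extends the claims to every $t$.
\end{proof}

\subsection{Degree of the canonical family}
The \textit{canonical family} of $\Omega$ is
\[\Omega_{y,t}=(\Phi_y\Omega)_t,\qquad(y,t)\in\mathbb{B}^3\times[-T,T].\]
It is continuous in $L^1$, and equals $\emptyset$ at $t=-T$ and $M$ at $t=T$. Since $k^2dA$ is conformally invariant, \eqref{eq:conf} and \eqref{eq:HK} give a constant $c_\Omega>0$ with
\begin{equation}\label{eq:family}
\cA(\Omega_{y,t})\le\cW(\Omega)-c_\Omega\int_\Sigma k^2\zeta_b^2.
\end{equation}
To detect its topology, we use the moment map
\[m(\Omega)=\Big(|\Omega|-|C(e_1,\tfrac\pi2)|,\ \int_\Omega x'\Big)\in\mathbb{R}^4.\]
Note that $\int_{C(a,\pi/2)}x'$ is a positive multiple of $a$. Hence $m$ does not vanish on the compact set of caps.

\begin{lemma}\label{lem:degree}
Suppose that $\pr\Sigma\ne\emptyset$. As $|y|\to1$, the $L^1$-distance from $\Omega_{y,t}$ to the set of caps tends to $0$, uniformly in $t$. For $\rho$ near $1$, the map $m(\Omega_{y,t})$ has degree $\pm(\chi(S^-)-1)$ about the origin on the boundary of $X_\rho=\bar{\mathbb{B}}^3_\rho\times[-T,T]$.
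\end{lemma}
\begin{proof}
Write $S^-=\{\phi\ge0\}$ for a Morse function $\phi$ on $S$ with regular value $0$, and define $Z(p)=\phi(p)p+\nabla\phi(p)\ne0$.

Let $y_j\to-p\in S$. Along a subsequence, the pairs $(\Phi_{y_j}\bar\Omega,M\setminus\Phi_{y_j}\Omega)$ converge in the Hausdorff sense. In stereographic coordinates this is a blowup, so there are three possible limits:
\begin{itemize}
\item $(M,\{-p\})$, with $\phi(p)\ge0$. We set $a=p$ and $r=\pi$.
\item $(\{-p\},M)$, with $\phi(p)\le0$. We set $a=-p$ and $r=0$.
\item The two sides of a half-plane, with $\phi(p)=0$. The wet region is a half-plane with inner normal $n=\nabla\phi(p)/|\nabla\phi(p)|$. On $S$, it is a disc $\{\langle x,n+dp\rangle\ge-d\}$ for some $d\in\mathbb{R}$. So the limit is a cap $C(a,r)$, with $a$ a positive multiple of $n+dp$.
\end{itemize}
In each case, the signed distances converge uniformly to $D(a,\cdot)-r/s$, which proves the first claim. In each case we also have $\langle a,Z(p)\rangle\ge0$.

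The first component of $m(\Omega_{y,t})$ is monotone in $t$ and has a unique zero $t(y)$, which is continuous in $y$. Let $B(y)=\int_{\Omega_{y,t(y)}}x'$. A linear homotopy joins $m$ to $(t-t(y),B(y))$ without zeros on $\pr X_\rho$. By the above, for $|y|=\rho$ near $1$, the vector $B(y)$ is never a negative multiple of $Z(-y/\rho)$. So the degree is $\pm\deg(Z/|Z|)$.

The fixed points of $Z/|Z|$ are the critical points of $\phi$ in $S^-$, and each has index $\operatorname{sgn}\det\nabla^2\phi$. The Lefschetz and Poincar\'e--Hopf theorems give $1+\deg(Z/|Z|)=\chi(S^-)$.
\end{proof}

Zeros of $m$ have strictly more energy than the half-equator:

\begin{lemma}\label{lem:gap}
We have $\disc^+:=\inf\{\cA(\Omega):m(\Omega)=0\}>\disc$.
\end{lemma}
\begin{proof}
By compactness and lower semicontinuity, it suffices to show that the $C(a,\pit)$ are the only minimisers of $\cA$ with their volume. Any minimiser is a smooth capillary region \cite{Ta,DM}. It has constant mean curvature and is stable under volume-preserving variations. Each component of $\Sigma$ is therefore totally umbilic, by \cite{WX19} if it has boundary and by \cite{BCE} if it is closed.

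A closed component has $Q(1)<0$. On a component with boundary, $\nu_0-hx_0\equiv-c$, so $(\Delta+|A|^2+2)v=2(h^2+s^2)$ and $Q(v)<0$. Stability then allows only one component. It cannot be closed, since we could slide it until it touched $S$ and obtain a minimiser which is not properly embedded. So the minimiser is a cap, and its volume forces $r=\pit$.
\end{proof}

\section{Capillary minimal surfaces of low index}\label{sec:index}

In this section, we classify the surfaces that our min-max argument can produce.

\begin{proposition}\label{prop:urbano}
Let $\Omega$ be a capillary region with $\Sigma$ minimal, $\cA(\Omega)>\disc$ and $\ind(Q)\le4$. Then $\Sigma$ is a rotationally symmetric annulus.
\end{proposition}
\begin{proof}
Following \cite{Zhu}, set $Q_*(f)=Q(f)+2\int_\Sigma f^2$, whose kernel contains $\nu_1,\nu_2,\nu_3$. We have $\det(e_0,\nu,\pr_1\nu,\pr_2\nu)=\pm k^2x_0$ in an orthonormal frame. So on a component that is not totally geodesic, the image of $\nu'/|\nu'|$ contains an open set, and $\nu'$ satisfies no homogeneous linear or quadratic relation. Since the first eigenvalue is simple, such a component has index at least $4$.

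There are no closed components, because $\Delta x_0=-2x_0$. Half-equators have index $1$, and any two of them intersect. Thus $\Sigma$ is connected and not totally geodesic. Moreover, if $\varrho>0$ is the first eigenfunction, then $Q_*\ge0$ on $\varrho^\perp$, with equality only on the span of $\nu_1,\nu_2,\nu_3$. The Hopf differential is real on $\pr\Sigma$, so $\Sigma$ is not a disc.

\textit{Step 1: Test functions.}
Let $Y$ be a curl-free vector field on $\Sigma$ that is tangent to $\pr\Sigma$. Set $f=-\frac12\div Y$ and $Z=Y+fx:\Sigma\to\mathbb{R}^4$. Then
\[\pr_jZ=(\nabla_jY+fe_j)-A(Y,e_j)\nu+(\pr_jf-Y_j)x,\]
so $|\nabla Z|^2=|\nabla Y|^2-2f^2+k^2|Y|^2+|\nabla f-Y|^2$. Bochner's formula gives
\[\int_\Sigma|\nabla Y|^2=\int_\Sigma\left(4f^2-(1-k^2)|Y|^2\right)+\int_{\pr\Sigma}q|Y|^2.\]
Using also $\int_\Sigma\langle\nabla f,Y\rangle=2\int_\Sigma f^2$ and $|A|^2=2k^2$, we find
\begin{equation}\label{eq:trace}
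\sum_{i=0}^3Q_*(Z_i)=Q(f).
\end{equation}
Every $f$ of mean zero arises in this way, by solving a Neumann problem. The fields with $f=0$ form a space of dimension $b_1(\Sigma)$.

Suppose that $Z\ne0$, $Q(f)\le0$ and $\int_\Sigma\varrho Z=0$. By \eqref{eq:trace}, $Q(f)=0$ and each $Z_i$ is a linear combination of $\nu_1,\nu_2,\nu_3$. The function $Z_0$ vanishes on $\pr\Sigma$ and satisfies the Robin condition, so it vanishes identically by unique continuation. Since $Z\perp\nu$, we conclude that
\begin{equation}\label{eq:killing}
Z=(0,e\times\nu'),\qquad f=\langle e\times\nu',x'\rangle
\end{equation}
for some nonzero $e\in\mathbb{R}^3$. If $f=0$, then $\Sigma$ is invariant under rotations about $e$, and the proposition follows.

\textit{Step 2: Topology.}
Let $\mathcal N$ be a 3-dimensional space of mean-zero functions on which $Q$ is negative definite. The fields $Z$ with $f\in\mathcal N$ form a space of dimension $3+b_1(\Sigma)$. If $b_1(\Sigma)\ge2$, a nonzero one satisfies the four conditions $\int\varrho Z=0$. It has $f=0$ by Step 1, so $\Sigma$ is rotationally symmetric, which is incompatible with $b_1(\Sigma)\ge2$. So $\Sigma$ is an annulus.

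\textit{Step 3: A reflection.}
The Hopf differential is now constant in cylindrical conformal coordinates $(\xi,\theta)$. After scaling these, the metric is $\lambda(d\xi^2+d\theta^2)$ with $k=1/\lambda$. The Gauss equation and the geodesic curvature of $\pr\Sigma$ give
\[(\pr_\xi^2+\pr_\theta^2)\log\lambda=2/\lambda-2\lambda,\qquad\pr_\eta\log\lambda=-2q=\pm2\cot\gamma/\lambda.\]
Differentiating in $\theta$, we see that the Shiffman function $f_0=\pr_\theta\log\lambda$ lies in the kernel of $Q$. It has mean zero.

If $f_0\ne0$, repeat the count of Step 2 with $\mathcal N\oplus\mathbb{R}f_0$. Either we are done, or $f_0$ has the form \eqref{eq:killing}. If $f_0=0$, it has that form with $e=0$. Along a boundary curve $\Gamma$, this relation says that the derivative of $2\sqrt\lambda$ equals that of $\pm sx_e$. As $\lambda=1/(s|\kappa|)$, the curvature $\kappa$ is a smooth function of $x_e$ on $\Gamma$.

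Let $n$ be the unit tangent of $\Gamma$ at a maximum of $x_e$. The reflection $\iota$ in $n^\perp$ fixes $e$, so it preserves $\Gamma$ by ODE uniqueness. Then $\Sigma$ and $\iota(\Sigma)$ have the same Cauchy data along $\Gamma$, and so they coincide.

\textit{Step 4: Conclusion.}
The reflection acts by $-1$ on $H^1(\Sigma)$, and $\nu_n$ is odd. Hence the fields $Z$ with $f\in\mathbb{R}\nu_n$ form a 2-dimensional space, on which $Z\circ\iota=-\iota Z$. For these, $\int\varrho Z\in\mathbb{R}n$, so a nonzero one has $\int\varrho Z=0$. As $Q(\nu_n)<0$, Step 1 gives $f=0$ and completes the proof.
\end{proof}

\section{Rotationally symmetric annuli}\label{sec:rot}

In this section, we separate the standard annuli from the other rotationally symmetric ones by their energy. We begin with an explicit competitor.

\begin{lemma}\label{lem:test}
There is a capillary region $\Omega^\circ$ bounded by an annulus, with $\chi(S^-)=2$, $\cW(\Omega^\circ)<4\pi$ and $\cW(\Omega^\circ)\le\pi^2+\frac32\pi c$.
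\end{lemma}
\begin{proof}
In the half-space model, rotate the arc $(\sqrt2s+\sin\theta,\cos\theta-c)$, $|\theta|\le\gamma$, about the vertical axis. Let $\Omega^\circ$ be the unbounded side. By \eqref{eq:GB}, and substituting $\sin\theta=s\xi$,
\[\cW(\Omega^\circ)-4\pi c=\int_{-\gamma}^\gamma\frac{\pi s^2\,d\theta}{\sqrt2s+\sin\theta}=\pi\int_0^1Pw_s\,d\xi,\]
where $P=\frac{\sqrt2}{1-\xi^2/2}$ and $w_s=\frac{s^2}{\sqrt{1-s^2\xi^2}}$. Note that $\int_0^1\xi w_s=1-c$ and $\frac52\xi\le P\le\sqrt2(1+\xi^2)$.

The functions $w_s$ and $4\xi-\sqrt2(1+\xi^2)$ are increasing on $[0,1]$, with positive integrals. Chebyshev's inequality therefore gives $\int Pw_s<4(1-c)$, which is the first bound. The second follows from $\int Pw_1=\pi$ and $\int P(w_1-w_s)\ge\frac52\int\xi(w_1-w_s)=\frac52c$.
\end{proof}

\begin{lemma}\label{lem:rot}
A rotationally symmetric, embedded capillary minimal annulus is either standard, or has $\cA\ge\pi^2+\frac{52}{27}\pi c$. Standard annuli satisfy $\nu_0<0$. If the infimum of their energies is less than $4\pi$, then it is attained.
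\end{lemma}
\begin{proof}
Write $x=(\rho\cos\varphi,\rho\sin\varphi,re^{i\theta})$, with $r=\sin\alpha$ and $\rho=\cos\alpha$. Parametrise the profile curve by arclength, which we call $\psi/2$. Minimality gives $r\rho^2\varphi'=E$ for a constant $E\in(0,\frac12]$, and hence, after translating $\psi$,
\[r^2=\tfrac12(1+\mu\cos\psi),\qquad\mu^2=1-4E^2.\]
Define $\vartheta$ continuously by $\tan\vartheta=\tan\psi/\sqrt{1-\mu^2}$, so that $\vartheta=\psi$ at multiples of $\pit$. Then
\[d\varphi=r\,d\vartheta,\qquad\alpha'=-\mu\sin\vartheta,\qquad\sin\psi=2r\rho\sin\vartheta.\]

The profile runs from $\varphi=-\pit$ to $\varphi=\pit$, so $\int r\,d\vartheta=\pi$. Since $r<1$ and $r(\vartheta)+r(\vartheta+\pi)=r+\rho>1$, the $\vartheta$-interval has length strictly between $\pi$ and $2\pi$. The contact angle condition says that $\alpha'$ takes the opposite values $\pm c$ at the two ends. So, allowing either sign of $\mu$, we may take the interval to be $[-\vartheta_1,\vartheta_1]$, where $\vartheta_1\in(\pit,\pi)$ and $c=|\mu|\sin\vartheta_1$. We use the subscript $1$ for all values at the endpoint. Then $|\Sigma|=2\pi\int_0^{\psi_1}r\,d\psi$.

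If $\mu>0$, then $\Omega$ contains the axis and $\Sigma$ is standard. Here
\[\nu_0=-\mu\sin\vartheta\sin\varphi-r\rho\varphi'\cos\varphi<0.\]
A sequence of standard annuli can only degenerate if $\mu\to1$. Since $E=sr_1\rho_1$ and $r_1^2<\frac12$, this forces $r_1\to0$, $\psi_1\to\pi$ and $|\Sigma|\to4\pi$. This proves the last claim.

If $\mu<0$, then $S^-$ is a band of area $4\pi\rho_1$. Integrating by parts,
\[\frac{|\Sigma|-\pi^2}{2\pi}=\int_0^{\psi_1}r\,d(\psi-\vartheta)=r_1(\psi_1-\vartheta_1)+\int_0^{\psi_1}(\vartheta-\psi)\frac{|\mu|\sin\psi}{4r}\,d\psi.\]
The function $\vartheta-\psi$ is nonnegative on $[0,\pit]$ and odd about $\pit$, while $r$ is increasing. So the last integral is nonnegative. Also $\psi_1-\vartheta_1\ge\sin\vartheta_1-\sin\psi_1\ge(1-2r_1\rho_1)c$. Therefore $\cA\ge\pi^2+2\pi c(r_1+2\rho_1^3)$. Finally, $r_1+2\rho_1^3\ge1-\rho_1^2+2\rho_1^3\ge\frac{26}{27}$.
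\end{proof}

\section{Min-max via the Allen--Cahn equation}\label{sec:AC}

The goal of this section is the following existence result.

\begin{theorem}\label{thm:minmax}
Let $\Omega$ be a capillary region with $\pr\Sigma\ne\emptyset$ and $\chi(S^-)\ne1$. Let $\Omega'_{y,t}$ be an $L^1$-continuous family which agrees with $\Omega_{y,t}$ outside a compact subset of $\mathbb{B}^3\times(-T,T)$. If $\sup\cA(\Omega'_{y,t})<L<4\pi$, then there is a capillary region with minimal boundary, index at most $4$, and energy in $(\disc,L)$.
\end{theorem}

\subsection{The functional}
Fix a small $\delta>0$. Let $W$ be a smooth even double-well potential, with critical points only at $0,\pm1$, such that $W(u)\le\frac12(1-|u|)^2$, with equality for $|u|\ge\delta$. Set
\[\sigma=\int_{-1}^1\sqrt{2W}\in[1-\delta^2,1],\qquad\lambda=\sqrt{\sigma(1-c)},\qquad g=\lambda-1.\]
For small $\delta$ we have $g<-\delta$. Then $\beta:=\int_{-1}^g\sqrt{2W}=\lambda^2/2$, and $\sigma-2\beta=\sigma c$. We consider
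\[E_\eps(u)=\int_M\mathfrak e_\eps(u),\qquad\mathfrak e_\eps(u)=\frac\eps2|\nabla u|^2+\frac{W(u)}\eps,\]
on $\mathcal H=g+H^1_0(M)$. If $E_\eps(u_\eps)$ is bounded as $\eps\to0$, then a subsequence converges in $L^1$ to $2\cdot1_\Omega-1$, for a set $\Omega$ of finite perimeter. The Modica--Mortola bound, applied to the extension of $u_\eps$ by $g$, gives
\begin{equation}\label{eq:liminf}
\liminf E_\eps(u_\eps)\ge\sigma|\Sigma|+(\sigma-\beta)|S^-|+\beta|S\setminus S^-|=\sigma\cA(\Omega)+4\pi\beta.
\end{equation}

Our choice of $W$ allows us to pass from sets to functions by solving a linear equation. Below, $z=\arcsin x_0$ is the latitude.

\begin{lemma}\label{lem:smooth}
There are maps $\Omega\mapsto u_\eps[\Omega]$, continuous from $L^1$ to $\mathcal H$, with the following properties. Uniformly on $\{\cA\le4\pi\}$, as $\eps\to0$ we have $u_\eps[\Omega]\to2\cdot1_\Omega-1$ in $L^1$ and
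\[E_\eps(u_\eps[\Omega])\le\cA(\Omega)+4\pi\beta+4\pi\delta^2+o(1).\]
\end{lemma}
\begin{proof}
Let $\ell=-\log\lambda$, $U=\{z>\eps\ell\}$ and $f=1_{\Omega\cap U}$. Define $u=u_\eps[\Omega]\in\mathcal H$ by $u-\eps^2\Delta u=2f-1$. Then
\[E_\eps(u)\le\hat E:=\int_M\frac\eps2|\nabla u|^2+\frac{(u-2f+1)^2}{2\eps}.\]
It suffices to bound $\hat E$, as this also gives the $L^1$ convergence.

Let $R=(1-\eps^2\Delta)^{-1}$ on $\mathbb{S}^3$, and let $f^*$ be the reflection of $f$ across $S$. The Dirichlet resolvent of $M$ is obtained from $R$ by odd reflection. Since $2f-1-g=2f-\lambda$, integration by parts gives
\[\hat E=\frac2\eps\langle f,R(1-f)\rangle+\frac2\eps\langle f,Rf^*\rangle-\frac{4\lambda}\eps\langle f,R1_{\{z<0\}}\rangle+\frac{\lambda^2}\eps\langle1_M,R1_{\{z<0\}}\rangle.\]
For fixed $d$, we have $R1_{\{z<\eps d\}}=\frac12e^{d-z/\eps}$ on $\{z>\eps d\}$, up to an error $O(\eps^2)$ in $L^1$. Indeed, the one-dimensional solution solves the equation up to such an error, and $R$ is an $L^1$-contraction. Call the first term above $K$, and set $I=\frac1\eps\int fe^{\ell-z/\eps}$. Using $f^*\le1_{\{z<-\eps\ell\}}$, we obtain
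\begin{equation}\label{eq:Ehat}
\hat E\le K-\lambda^2I+4\pi\beta+o(1).
\end{equation}

The kernel of $R$ is positive and radial. It is asymptotic to $e^{-r/\eps}/(4\pi\eps^2r)$, and has first moment $(2+o(1))\eps$. Let $U'$ be either $U$ or $\mathbb{S}^3$, so that minimising geodesics between points of $U'$ stay in $U'$. We bound $|f(x)-f(\tilde x)|$ by the variation of $f$ along the geodesic, and use the invariance of Liouville measure. As $|\langle w,n\rangle|$ has average $\frac12$ over unit vectors $w$, this gives
\[\frac2\eps\langle f,R(1_{U'}-f)\rangle\le(1+o(1))\operatorname{Per}(f;U').\]
Let $S_U$ be the trace of $\Omega\cap U$ on $\pr U$. The two choices of $U'$ yield
\[K\le|\Sigma\cap U|+I+o(1),\qquad K\le|\Sigma\cap U|+|S_U|+o(1).\]
Combining these with weights $\lambda^2$ and $1-\lambda^2$, \eqref{eq:Ehat} becomes
\[\hat E\le|\Sigma\cap U|+(1-\lambda^2)|S_U|+4\pi\beta+o(1).\]
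Finally, $1-\lambda^2\le c+\delta^2$, and $|S_U|\le|S^-|+|\Sigma\setminus U|$ because $\div\pr_z\le0$.
\end{proof}

\subsection{Limits of critical points}

\begin{proposition}\label{prop:limit}
Let $u_\eps\in\mathcal H$ be critical points of $E_\eps$, along a sequence $\eps\to0$, with $E_\eps(u_\eps)\to\sigma L_0+4\pi\beta$ and $L_0<4\pi$. Then a subsequence converges in $L^1$ to $2\cdot1_\Omega-1$, where $\Omega$ is a capillary region with minimal (possibly empty) boundary and $\cA(\Omega)=L_0$. If each $u_\eps$ has index at most $4$, then $\ind(Q)\le4$.
\end{proposition}
\begin{proof}
The maximum principle gives $|u_\eps|<1$, and Schauder estimates bound $\eps^j\nabla^ju_\eps$ up to the boundary. We often drop the subscript $\eps$.

\textit{Step 1: Modica's inequality \cite{Mo}.}
We claim that $P=\frac\eps2|\nabla u|^2-\frac1\eps W(u)\le0$. Where $\nabla u\ne0$, Bochner's formula gives
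\[\Delta P\ge\frac{2W'(u)}{\eps^2|\nabla u|^2}\langle\nabla u,\nabla P\rangle+2\eps|\nabla u|^2.\]
So a positive maximum of $P$ would lie on $S$, with $\pr_zP\ne0$ by the Hopf lemma. But $u$ is constant on the totally geodesic $S$, so there $\pr_zP=\pr_zu\,(\eps\Delta u-W'/\eps)=0$.

\textit{Step 2: The limit varifold.}
Pass to a subsequence along which $\mathfrak e_\eps\to\mu$ and $\eps\,du\otimes du\to\mathbf T$ as measures on $M$. By Step 1, $\operatorname{tr}\mathbf T\le\mu$. For $X$ tangent to $S$, criticality gives
\begin{equation}\label{eq:stress}
\int_M\mathfrak e_\eps\div X=\eps\int_M\langle\bar\nabla_{\nabla u}X,\nabla u\rangle.
\end{equation}
In $\mathring M$ we apply the theorem of Hutchinson and Tonegawa \cite{HT} (see \cite{Gu} for manifolds). It gives $P\to0$ in $L^1_{\mathrm{loc}}$, and convergence of the diffuse varifolds to $\sigma\bV_I$, where $\bV_I$ is integral, with odd multiplicity on $\Sigma$ and even multiplicity elsewhere.

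In the limit of \eqref{eq:stress}, take $X=\phi\,z\,\psi(z/r)\pr_z$, where $\phi$ is arbitrary and $\psi$ is a cutoff, and let $r\to0$. This shows that $\mathbf T(e_0,e_0)=\mu$ on $S$. As $\mathbf T\ge0$ and $\operatorname{tr}\mathbf T\le\mu$, we get $\mathbf T=(e_0\otimes e_0)\mu$ there. Hence $P\to0$ in $L^1(M)$, and the diffuse varifolds converge to a stationary varifold whose part on $S$ is tangent to $S$. By monotonicity, it has the form $\sigma\bV_I+\theta[S]$ for a bounded function $\theta$.

\textit{Step 3: Quantisation on the barrier.}
We claim that, almost everywhere,
\begin{equation}\label{eq:quant}
\theta=\beta+\sigma c\,1_{S^-}\qquad\text{or}\qquad\theta\ge\sigma+\beta.
\end{equation}
At almost every $p\in S$, the varifold $\bV_I$ has density zero, $\theta$ has a Lebesgue point, and $1_\Omega$ attains its trace. Blow up at such a point and take a diagonal sequence. In Fermi coordinates $(w,z)$, we obtain solutions with $\eps\to0$, for metrics converging smoothly to the Euclidean one. They satisfy $\mathfrak e_\eps\to\theta(p)\,dw|_{\{z=0\}}$ as measures, and in $L^1_{\mathrm{loc}}$
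\[\eps|\nabla_wu|^2+|P|\to0,\qquad u\to u_\infty:=2\cdot1_{S^-}(p)-1.\]
Let $\theta_\eps(w)=\int\psi(z)\mathfrak e_\eps\,dz$. Taking $X=\psi(z)Y(w)$ in \eqref{eq:stress} gives $|\int\theta_\eps\div Y|\le o(1)\|Y\|_{C^1}$. Allard's strong constancy lemma \cite[1.(4)]{Al} states that nonnegative, $L^1$-bounded functions with this property approach constants in $L^1_{\mathrm{loc}}$. So $\theta_\eps\to\theta(p)$ in $L^1_{\mathrm{loc}}$.

Next, fix a small $b>0$. Let $\xi$ be the odd function which is $0$ on $[0,|g|]$, equals $u-1$ on $[1-b,1]$, and is linear in between. We test the equation with $\xi(u)$ times a cutoff, which is allowed since $\xi(g)=0$. We have $\xi W'\ge0$ and $\xi'\ge-Cb$ everywhere, while $\eps\xi'|\nabla u|^2+\xi W'/\eps=2\mathfrak e_\eps$ where $|u|>1-b$. So the local energy in $\{|u|>1-b\}$ is at most $Cb+o(1)$.

By Fubini and Chebyshev, we may choose vertical segments on which this last bound and all the $L^1$ convergences above hold, with $\theta_\eps\to\theta(p)$ and vanishing energy where $\psi\ne1$. On such a segment, $\frac{\eps^2}2(\pr_zu)^2-W(u)$ is $C/\eps$-Lipschitz with $L^1$ norm $o(\eps)$, so it tends to $0$ uniformly. Hence $u$ is strictly monotone on each interval where $|u|<1-b$, and the energy of these intervals is $\int\sqrt{2W(u)}\,|\pr_zu|+o(1)$.

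If $u$ goes directly from $g$ to the well $u_\infty$, the cost is $\beta+\sigma c\,1_{S^-}(p)+O(b)$. Otherwise it also makes a full crossing between the wells, and the cost is at least $\sigma+\beta-O(b)$. Letting $b\to0$ proves \eqref{eq:quant}.

It follows that $\bV=\bV_I+\sigma^{-1}(\theta-\beta)[S]$ is a nonnegative stationary varifold of mass $L_0<4\pi$. By \eqref{eq:density}, the second alternative in \eqref{eq:quant} does not occur, and $\bV_I$ has multiplicity one. Thus $\bV=\bV(\Omega)$ and $\cA(\Omega)=L_0$.

\textit{Step 4: Regularity.}
Let $\mathbf C$ be a tangent cone of $\bV$ at $p$, and let $\Omega_\infty$ be the corresponding blowup of $\Omega$. The bounds \eqref{eq:density} also hold for $\mathbf C$. Away from the barrier, $\mathbf C$ is integral and agrees mod $2$ with $\pr\Omega_\infty$, by \cite{Wh}. Its link there is a geodesic net \cite{AA}, whose vertices have even valence less than $4$. So the link is smooth. If $p\in\mathring M$ lies in the support of $\bV$, then $\mathbf C$ is a plane of multiplicity one and Allard's regularity theorem applies.

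Now let $p\in S$. The link in the open hemisphere consists of half great circles, and there is at most one, since $\Theta(p)<1$. The cone is also the limit of a diagonal sequence of rescaled solutions, so Step 3 applies to it and gives $\mathbf C=\bV(\Omega_\infty)$. We use two results from \cite[Section 1]{DEGL} on stationary varifolds $\bV_I+c[S^-]$ with $\bV_I$ integral and $0<c<1$:
\begin{itemize}
\item Near a boundary point with $\Theta<1$, the measure $\|\bV_I\|$ is Ahlfors regular.
\item If a tangent cone at $p$ is that of a wedge with contact angle $\gamma$, then near $p$ the support of $\bV_I$ is a $C^{1,\alpha}$ surface meeting $S$ at angle $\gamma$.
\end{itemize}
If $\mathbf C$ contains an interior half-plane, stationarity forces its angle to be $\gamma$. The second result and Schauder theory then give smoothness.

Otherwise, $\Omega_\infty$ is empty or the whole half-space, and the rescalings of $\bV_I$ tend to zero. This is clear in the first case. In the second, the dry area in a ball is at most the mass of $\bV_I$ plus $o(1)$, by the divergence theorem. Since $c<1$, any remaining mass of $\bV_I$ would make the density exceed $c$. By Ahlfors regularity, $p$ is then not in the support of $\bV_I$.

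\textit{Step 5: Index.}
We use inner variations, as in \cite{Le,Ga}. Let $X$ be tangent to $S$, with flow $\Psi_t$. Since $P\to0$ in $L^1(M)$, changing variables gives
\[E_\eps(u\circ\Psi_t^{-1})\to\int\tfrac12\left(1+|(d\Psi_t^{-1})^*n|^2\right)\operatorname{Jac}\Psi_t\,d\mu,\]
together with all $t$-derivatives, where $n$ is the unit normal of $\Sigma\cup S$. The area Jacobian is $|(d\Psi_t^{-1})^*n|\operatorname{Jac}\Psi_t$, so the Hessian of $E_\eps$ at $u$ satisfies
\[E_\eps''(\pr_Xu,\pr_Xu)\to\sigma Q(\langle X,\nu\rangle)+\int\langle\bar\nabla_nX,n\rangle^2d\mu.\]
Given a finite-dimensional space on which $Q$ is negative definite, realise it linearly as normal components of such fields $X$. Without changing $X$ on $\Sigma\cup S$, we may arrange that $\langle\bar\nabla_nX,n\rangle$ stays bounded and vanishes outside an arbitrarily small neighbourhood of $\pr\Sigma$. Then $E_\eps''$ is negative definite on a space of the same dimension, for small $\eps$.
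\end{proof}

\subsection{The min-max argument}

\begin{proof}[Proof of Theorem \ref{thm:minmax}]
Extend $m$ to $\mathcal H$ by replacing $1_\Omega$ with $\frac{1+u}2$. For each small $\eps$, Lemmas \ref{lem:degree} and \ref{lem:smooth} allow us to choose $\rho$ so close to $1$ that, on $\pr X_\rho$,
\begin{equation}\label{eq:bdry}
E_\eps(u_\eps[\Omega'_{y,t}])\le\disc+4\pi\beta+4\pi\delta^2+o(1),
\end{equation}
and $m(u_\eps[\Omega'_{y,t}])$ is nonzero, with nonzero degree.

Let $\omega_\eps$ be the infimum of $\max E_\eps$ over all continuous maps $X_\rho\to\mathcal H$ with these boundary values. Each such map meets $\{m=0\}$. So \eqref{eq:liminf} and Lemma \ref{lem:smooth} give
\[\sigma\disc^+-o(1)\le\omega_\eps-4\pi\beta\le\sup\cA(\Omega'_{y,t})+4\pi\delta^2+o(1).\]
By Lemma \ref{lem:gap}, we may fix $\delta$ so small that $\sigma\disc^+>\disc+4\pi\delta^2$ and $\sup\cA(\Omega'_{y,t})+4\pi\delta^2<\sigma L$. Then $\omega_\eps$ exceeds the boundary values \eqref{eq:bdry}.

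The functional $E_\eps$ is $C^2$, satisfies the Palais--Smale condition and has Fredholm Hessian. For such functionals, a $4$-parameter min-max value exceeding the boundary values is attained by a critical point of index at most $4$ \cite[Chapter 10]{Gh}. Proposition \ref{prop:limit} completes the proof.
\end{proof}

\section{Proofs of the main results}\label{sec:proofs}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First apply Theorem \ref{thm:minmax} to the canonical family of the region $\Omega^\circ$ from Lemma \ref{lem:test}, with $L$ slightly larger than $\cW(\Omega^\circ)$. By Proposition \ref{prop:urbano} and Lemma \ref{lem:rot}, the result is a standard annulus. Hence $\ann\le\cW(\Omega^\circ)<4\pi$, and $\ann$ is attained. The canonical family of a standard annulus contains a zero of $m$, so $\ann\ge\disc^+>\disc$.

Now let $\Omega$ be as in the statement. Every family as in Theorem \ref{thm:minmax} satisfies
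\begin{equation}\label{eq:width}
\sup\cA(\Omega'_{y,t})\ge\ann,
\end{equation}
since otherwise the same argument would produce a standard annulus of energy less than $\ann$. Together with \eqref{eq:family}, this proves $\cW(\Omega)\ge\ann$.

Suppose that $\cW(\Omega)=\ann$. By \eqref{eq:family} and \eqref{eq:width}, there is $b\in\bar{\mathbb{B}}^3$ with $k\zeta_b\equiv0$. The open set $\{\zeta_b\ne0\}$ is umbilic, so $\zeta_b$ is locally constant on it. As $\Sigma$ is connected and is not a disc, it follows that $\zeta_b\equiv0$.

If $|b|=1$, then $\zeta_{rb}=(1-r)h$. For the conformal image corresponding to $rb$, dominated convergence gives
\[\int h_y^2\,dA_y=\int_\Sigma\frac{(1-r)^2h^2}{(1+rx_b)^2}\to0\qquad\text{as }r\to1.\]
This limit is a conformal blowup at $-b\in S$, under which $\cA$ tends to $0$, $4\pi c$ or $\disc$. So $\cW(\Omega)\le\disc$, a contradiction. Thus $|b|<1$, and after a conformal map we may assume that $\Sigma$ is minimal.

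By Proposition \ref{prop:urbano} and Lemma \ref{lem:rot}, it remains to show that $\ind(Q)\le4$. We first claim that $\sup\cA(\Omega_{y,t})<\ann$ outside any neighbourhood of $(y,t)=(0,0)$. For $y$ bounded away from $0$, this follows from \eqref{eq:family}, because now $\zeta_b=-\nu_b$. For small $t_0>0$, \eqref{eq:ode} gives $h<0$ on the boundary of $\Omega_{0,t_0}$, and $\cA(\Omega_{0,t_0})<\ann$. Both properties persist for $\Omega_{y,t_0}$ when $y$ is small. The last part of Proposition \ref{prop:HK} then gives $\cA(\Omega_{y,t})\le\cA(\Omega_{y,t_0})$ for $t\ge t_0$. The case $t\le-t_0$ is symmetric, and the claim follows.

Near $(0,0)$ the canonical family is smooth, with normal velocities spanning $\{tv+\nu_b\}$. On this space $Q$ is negative definite, since
\[Q(tv+\nu_b)=-t^2\int_\Sigma|A|^2v-2\int_\Sigma(tv+\nu_b)^2.\]
If $\ind(Q)\ge5$, we may extend it to a 5-dimensional negative space by the normal component of a field $X$ tangent to $S$. Let $\Psi_r$ be the flow of $X$. Then $\cA(\Psi_r\Omega_{y,t})$ has a strict local maximum at $(y,t,r)=0$. Let $r(y,t)$ be a small bump function supported near the origin, with $r(0,0)>0$. The family $\Omega'_{y,t}=\Psi_{r(y,t)}\Omega_{y,t}$ has $\sup\cA<\ann$, contradicting \eqref{eq:width}.

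The converse statement follows from the conformal invariance of $\cW$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:main}]
For minimal surfaces $\cW=\cA$. So if $\chi(S^-)\ne1$, the result follows from Theorem \ref{thm:main} and the last part of its proof.

Suppose that no $\gamma_0$ exists. Then there are angles $\gamma_j\to\pit$ and connected, non-totally geodesic capillary minimal surfaces $\Sigma_j$, with $\chi(S_j^-)=1$ and energy at most $\mathsf a_{\gamma_j}\le\pi^2+o(1)$.

Their curvatures are uniformly bounded. Otherwise, rescaling at points of maximal curvature, and reflecting if the limit has boundary, would give a nonflat, properly embedded minimal surface in $\mathbb{R}^3$ with density at infinity at most $\pit<2$. As in Step 4 of Proposition \ref{prop:limit}, its tangent cone at infinity would be a plane of multiplicity one, which contradicts monotonicity.

A subsequence therefore converges smoothly, with multiplicity one by the area bound, to a free boundary minimal surface of area at most $\pi^2$. By \cite{MN}, its double is an equator or a Clifford torus. So for large $j$, $\Sigma_j$ is a disc or an annulus. A disc is totally geodesic, and for an annulus $\chi(S_j^-)$ is even. Either case is a contradiction.
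\end{proof}

\end{document}
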